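# Multiplicity is not a bi-Lipschitz invariant of complex hypersurfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct normal homogeneous hypersurfaces in $\mathbb C^{12}$ that have different degrees and are bi-Lipschitz homeomorphic for the Euclidean metric. The homeomorphism extends to a bi-Lipschitz homeomorphism of $\mathbb C^{12}\times\mathbb R$. Thus the outer Lipschitz geometry of a hypersurface does not determine its multiplicity, and the ambient metric version of Zariski's multiplicity conjecture fails in every codimension at least two.

## 1. Introduction

Zariski [Za] asked whether the embedded topology of a reduced complex hypersurface germ determines its multiplicity. Counterexamples were announced in 2026; see the account in [S2]. We consider the metric form of the question. Sets carry the Euclidean (outer) metric, and an equivalence is *ambient* if it extends to the surrounding space.

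The following was known.

* Sampaio [S1] proved that bi-Lipschitz homeomorphic germs have bi-Lipschitz homeomorphic tangent cones. He deduced that multiplicity one is a bi-Lipschitz invariant. His theorem also leads to a reduction of the general question to cones [FS, BFS].
* Multiplicity is a bi-Lipschitz invariant of germs of dimension at most two (Fernández de Bobadilla, Fernandes and Sampaio [BFS]). This covers hypersurfaces in $\mathbb C^3$.
* It is not an invariant in dimension at least three (Birbrair, Fernandes, Sampaio and Verbitsky [BFSV]; also Fernandes, Jelonek and Sampaio [FJS]). Those examples have codimension at least three. Jelonek [J] singled out hypersurfaces in $\mathbb C^n$, $n>3$, as the important open case.
* Multiplicity is an ambient bi-Lipschitz invariant of hypersurfaces in $\mathbb C^n$ for $n\le4$ (Sampaio [S2]).

We answer the hypersurface question negatively.

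**Theorem 1.** *There are irreducible homogeneous polynomials $f,f'\in\mathbb C[x_1,\dots,x_{12}]$ of different degrees, with normal zero sets $X,X'$, and a norm-preserving bi-Lipschitz homeomorphism*
$$\Psi:\mathbb C^{12}\times\mathbb R\to\mathbb C^{12}\times\mathbb R\qquad\text{with}\qquad\Psi(X\times0)=X'\times0 .$$
*There are such pairs of arbitrarily large degree.*

**Corollary 2.**

1. *For every $n\ge12$, neither the multiplicity of a hypersurface germ in $\mathbb C^n$ nor the degree of an affine hypersurface in $\mathbb C^n$ is a bi-Lipschitz invariant.*
2. *For every $c\ge2$, multiplicity is not an ambient bi-Lipschitz invariant of normal complete intersections of codimension $c$.*
3. *The Euler characteristic of the Milnor fibre is not a bi-Lipschitz invariant of a hypersurface germ.*

Our examples are not ambient homeomorphic in $\mathbb C^{12}$ itself (Section 6). The ambient conjecture in codimension one is therefore not settled here. Theorem 1 shows that it becomes false when one real dimension is added to the ambient space.

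**Method.** We take $f=\operatorname{Pf}(\varphi)+u^2+v^3+w^5$, where $\varphi$ is a skew-symmetric matrix of forms and $u,v,w$ are forms. The projective hypersurface $V$ is singular along a smooth surface $Z$. The transversal singularity has a Brieskorn sphere as its link, so $V$ is a topological manifold. We show that $\chi(Z)$ and $\chi(V)$ determine the Lipschitz type of the cone. We then match these two numbers for different degrees.

The idea that a link can forget the degree comes from [BFSV]. The handlebody arguments follow Wall [Wa] and Levine [L1, L2]. Matching characteristic numbers through power sums is in the spirit of Libgober and Wood [LW].

## 2. The hypersurfaces

Call a sequence of integers $a_1,\dots,a_{2k}\ge0$, with $k\ge2$, *admissible* if at most one $a_i$ is zero and $d=\sum a_i$ is divisible by $60$. Let $E=\Lambda^2\mathbb C^{2k}\oplus\mathbb C^3$. Give its coordinates $\varphi_{ij},u,v,w$ the positive weights $a_i+a_j,\ d/2,\ d/3,\ d/5$. Then
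$$F=\operatorname{Pf}(\varphi)+u^2+v^3+w^5$$
has weighted degree $d$. Stratify $F^{-1}(0)$ by its smooth locus and the sets
$$O_c=\{\operatorname{corank}\varphi=c,\ u=v=w=0\},\qquad c=4,6,\dots,$$
which have codimension $\binom c2+3$ in $E$.

**Lemma 3.** *There is a map $\Phi:\mathbb C^{13}\to E$, each of whose components is a form of degree equal to the corresponding weight, such that $\Phi$ is transverse to all strata outside $0$ and $\Phi^{-1}(O_4)\setminus0$ is 2-connected.*

*Proof.* The group $SL_{2k}$ acts transitively on $O_4$. The stabilizer is an extension of $Sp_{2k-4}\times SL_4$ by a unipotent group, so it is connected and simply connected. Hence $O_4$ is 2-connected.

List the coordinates of $E$ as $y_1,\dots,y_r$, with weights $w_1\ge\dots\ge w_r$. Put $\mathbb E_0=((\mathbb C^{13}\setminus0)\times E)/\mathbb C^*$. Inductively, let $\mathbb E_j\subset\mathbb E_{j-1}$ be the zero set of a general weighted form of degree $w_j$ in $x,y_j,\dots,y_r$.

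This equation expresses $y_j$ as a polynomial in $x,y_{j+1},\dots,y_r$. So $\mathbb E_j$ is the total space of $\bigoplus_{i>j}\mathcal O(w_i)$ over $\mathbb P^{12}$, and $\mathbb E_r$ is the graph of a map $\Phi$ of the required form.

The forms of degree $w_j$ embed $\mathbb E_{j-1}$ in a projective space, since on each chart $x_i=1$ they include all affine coordinates. Thus $\mathbb E_j$ is a general hyperplane section of $\mathbb E_{j-1}$, and Bertini's theorem gives transversality.

Let $Y_0=((\mathbb C^{13}\setminus0)\times O_4)/\mathbb C^*$ and $Y_j=Y_0\cap\mathbb E_j$. Then $\dim Y_j=r+3-j\ge3$. By the Lefschetz theorem for general hyperplane sections of smooth quasi-projective varieties [GM, II.1.2], the pair $(Y_{j-1},Y_j)$ is $(\dim Y_j)$-connected. So $(Y_0,Y_r)$ is 3-connected, and so is the corresponding pair of $\mathbb C^*$-bundles. Since $(\mathbb C^{13}\setminus0)\times O_4$ is 2-connected, the lemma follows. ∎

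Put $\tilde f=F\circ\Phi$. Outside $0$, the map $\Phi$ misses the strata $O_c$ with $c\ge6$, which have codimension at least $18$. So the singular locus of $\tilde V=\{\tilde f=0\}\subset\mathbb P^{12}$ is a smooth threefold $\tilde Z$.

Choose coordinates so that $x_{13}=0$ is a general hyperplane, and set
$$f=\tilde f|_{x_{13}=0},\qquad X=f^{-1}(0)\subset\mathbb C^{12},\qquad V=\mathbb P(X)\subset\mathbb P^{11}.$$
The singular locus of $V$ is a smooth surface $Z$. In particular, $f$ is irreducible of degree $d$ and $X$ is normal.

Let $S=S^{24}$ be the unit sphere of $\mathbb C^{12}\times\mathbb R\subset\mathbb C^{13}$, and write $t$ for the real coordinate $x_{13}$. Let $\pi:S^{23}\to\mathbb P^{11}$ be the Hopf map on the equator $t=0$. Define
$$K=\pi^{-1}V,\qquad\Sigma=\pi^{-1}Z,$$
$$W=S\cap\{\tilde f=0,\ t\ge0\},\qquad Q=W\cap\Phi^{-1}(O_4).$$
Their real dimensions are $21,5,22,6$. Both $S$ and its equator are transverse to the strata of $\tilde f^{-1}(0)$, because these strata are $\mathbb C^*$-invariant and the hyperplane is general. Projection identifies $W\setminus K$ with $\tilde V\setminus V$, and $Q\setminus\Sigma$ with $\tilde Z\setminus Z$.

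Put
$$e(z)=z_1^2+\dots+z_7^2+z_8^3+z_9^5 .$$
For small $\varepsilon>0$, let $Q^+=S\cap\Phi^{-1}(O_4)\cap\{t\ge-\varepsilon\}$. This is $Q$ with a collar attached.

**Lemma 4.**

1. *$Z$ and $\Sigma$ are simply connected, $\pi_2(Z)$ contains a class of degree one, and $H_2(\Sigma)$ is free of rank $\chi(Z)-3$. The manifold $Q$ is homotopy equivalent to a bouquet of 3-spheres.*
2. *For a small closed ball $D\subset\mathbb C^9$ there is a smooth tubular neighbourhood $\tau:Q^+\times D\to S$ with $\tilde f(\tau(y,z))=e(z)$, and with $t(\tau(y,z))=t(y)$ when $|t(y)|\le\varepsilon$.*
3. *$W$ is a topological manifold with boundary $K$, and is homotopy equivalent to a bouquet of 11-spheres. The manifold $K$ is 9-connected, and $H_{10}(K)$ is free of rank $\chi(V)-11$.*

*Proof.* (1) By Lemma 3, $\tilde Z$ is simply connected and the degree map $H_2(\tilde Z)\to\mathbb Z$ is an isomorphism. By Lefschetz, $Z$ is simply connected and the degree map on $\pi_2(Z)=H_2(Z)$ is onto. Hence $\Sigma$ is simply connected, and $H_2(\Sigma)$ is the kernel of this map.

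The interior of $Q$ is a smooth affine threefold. So $Q$ has the homotopy type of a 3-complex, and $\pi_1\Sigma\to\pi_1Q$ is onto. The exact sequence
$$H_1(Z)\to H_2(\tilde Z\setminus Z)\to H_2(\tilde Z)\to H_0(Z)$$
gives $H_2(Q)=0$.

(2) By (1), the rank four bundle $\ker\varphi$ on $Q^+$ has a frame $k_1,\dots,k_4$. Extend it to a neighbourhood, and choose a complementary subbundle, on which $\varphi$ is nondegenerate. Project the $k_i$ so that they are $\varphi$-orthogonal to this complement. Then $\operatorname{Pf}\varphi$ is a nowhere zero function times the Pfaffian of the $4\times4$ matrix $(\varphi(k_i,k_j))$. We absorb this function into $k_1$.

The $4\times4$ Pfaffian is a nondegenerate quadratic form in six variables. Diagonalize it and adjoin $u,v,w$. This gives a map $z$ to $\mathbb C^9$ with $\tilde f=e(z)$. By transversality, $dz$ trivializes the normal bundle of $Q^+$.

Choose a smooth local retraction $\rho$ onto $S\cap\Phi^{-1}(O_4)$ that preserves $t$ near $|t|\le\varepsilon$. This is possible because $t$ is a submersion there. Take $\tau=(\rho,z)^{-1}$.

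The same calculation with local holomorphic frames shows that along $Z$ the hypersurface $V$ is locally isomorphic to $\mathbb C^2\times e^{-1}(0)$.

(3) The link of $e^{-1}(0)$ is a homotopy 15-sphere [Br]. So $C=e^{-1}(0)\cap D$ is a topological 16-ball, and $W$, $K$, $V$ are topological manifolds.

The complement of a general hyperplane section in any projective hypersurface is homotopy equivalent to a bouquet of spheres of middle dimension [DP]. This applies to $W$. The link of any hypersurface in $\mathbb C^{12}$ is 9-connected [Mi, Theorem 5.2].

By Lefschetz, $H_i(V)\to H_i(\mathbb P^{11})$ is bijective for $i\le9$ and onto for $i=10$. Poincaré duality then shows that $H_{10}(V)$ is free of rank $\chi(V)-10$. By the Gysin sequence, $H_{10}(K)$ is the kernel of the surjection $H_{10}(V)\to H_8(V)=\mathbb Z$. ∎

On $\mathbb P^{11}$ we regard $\varphi$ as a map $A^*\to A$, where $A=\bigoplus\mathcal O(a_i)$. Let $G=(\ker\varphi|_Z)^*$, and let $h$ be the hyperplane class. The bundle $A^*/\ker\varphi$ is symplectic, so $c_1(G)=dh$. The normal bundle $\nu$ of $Z$ satisfies
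$$\begin{aligned}\nu&=\Lambda^2G\oplus\mathcal O(d/2)\oplus\mathcal O(d/3)\oplus\mathcal O(d/5),\\ c(\Lambda^2G)&=1+3dh+\bigl(3d^2h^2+2c_2(G)\bigr).\end{aligned}\tag{1}$$
Up to a constant matrix, the trivialization $dz$ of $\pi^*\nu$ is induced by a frame of $\pi^*G$ and the tautological frames of the three line bundles.

## 3. Two numbers determine the Lipschitz type

Primes will refer to a second hypersurface, built from another admissible sequence.

**Theorem 5.** *If $\chi(Z)=\chi(Z')$ and $\chi(V)=\chi(V')$, then there is a bi-Lipschitz homeomorphism $\psi:S\to S$ with $\psi(K)=K'$.*

### 3.1. Framed handlebodies

Let $j\in\{3,11\}$. Let $M^{2j}\subset S$ be a $(j-1)$-connected smooth submanifold with a framing of its normal bundle.

The normal bundle in $S$ of an embedded sphere $S^j\subset M$ has a standard trivialization, complementary to $TS^j\oplus\mathbb R=\mathbb R^{j+1}$. The framing of $M$ therefore defines an element
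$$q\in\pi_j\bigl(SO(24-j)/SO(j)\bigr)=\mathbb Z/2 .$$
This is the Kervaire form [KM, §8], [L1]. It depends only on the homology class of the sphere, and
$$q(x+y)=q(x)+q(y)+x\cdot y\pmod2 .$$
In particular, $q$ is linear on the radical of the intersection form. The homotopy sequence of the Stiefel manifold gives two facts.

* **(Q1)** If the normal bundle of the sphere in $M$ is nontrivial, then $q=1$.
* **(Q2)** Let $j=3$. Any trivialization of the normal bundle of the sphere in $M$, together with the framing of $M$, differs from the standard trivialization by some $\xi\in\pi_3(SO)=\mathbb Z$. Then $q=\xi\bmod2$.

A *handlebody* will mean such an $M$ that consists of a disc with $j$-handles attached.

**Lemma 6.** *A handlebody $H\subset S$ is determined up to framed isotopy by the isomorphism class of $(H_j(H),\cdot\,,q)$.*

*Suppose that $H_{j-1}(\partial H)$ is free of rank $b$ and that $q$ is nonzero on the radical. Then $H$ is framed isotopic to a boundary connected sum $B_b\natural U$ of handlebodies lying in disjoint balls, where $B_b$ depends only on $j$ and $b$, and $\partial U$ is a homotopy sphere.*

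*Proof.* Take two handlebodies with isomorphic data. By handle slides, choose handle decompositions that realize corresponding bases. Make the two framed 0-handles coincide.

The attaching spheres form two links of $(j-1)$-spheres in $S^{2j-1}$. Their linking numbers are the intersection numbers, so they agree. As $j\ge3$, the links are isotopic [Wa], and we make them coincide.

The cores of the handles are now homotopic relative to their boundaries in the complement of the 0-handle. They are isotopic by general position, since $24\ge2j+2$.

A framed handle with a given core is determined by its normal frame along the core. Relative to the boundary, two such frames differ by an element of $\pi_j(SO(24-j)/SO(j))$. This element is the difference of the values of $q$, so it vanishes. This proves the first statement.

The group $H_{j-1}(\partial H)$ is the cokernel of the intersection form. If it is free of rank $b$, the form is the orthogonal sum of a radical $\mathbb Z^b$ and a unimodular form. All nonzero homomorphisms $\mathbb Z^b\to\mathbb Z/2$ are equivalent under $GL_b(\mathbb Z)$.

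Realize the two summands by sub-handlebodies $B_b$ and $U$, and move copies of them into disjoint balls. By the first statement, their sum is framed isotopic to $H$, and $B_b$ depends only on $j$ and $b$. Unimodularity makes $\partial U$ a homotopy sphere. ∎

### 3.2. Two parity computations

Let $W_0=W\setminus\tau(Q\times\operatorname{int}D)$ and $K_0=K\cap W_0$. We have removed bundles of open 16-balls, so the inclusions $W_0\subset W$ and $K_0\subset K$ are 15-connected. Frame $W_0$ by $d\tilde f$, and frame $Q$ by $dz$.

**Lemma 7.** *The form $q$ is nonzero on the image of $H_{11}(K_0)\to H_{11}(W_0)$, and on the image of $H_3(\Sigma)\to H_3(Q)$.*

*Proof for $K_0$.* Choose a 10-cycle $\bar x$ of degree one in $V$. Since $H_{10}(V,V\setminus Z)=H^{10}(Z)=0$, we may take it in $V\setminus Z$. Let $x=\pi^{-1}\bar x$. Let $x^+\subset S^{23}$ be a small push-off of $x$ along the normal vector field of $K$ on which $df=1$. As $d$ is even, $x^+$ is invariant under the antipodal map.

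Choose a linear subspace $L=\mathbb P^5$ disjoint from $\bar x$, and take the push-off small enough to miss $\pi^{-1}L$. Write $\bar x-L=\partial\bar b$, with $\bar b$ transverse to $\pi|_{x^+}$. Then
$$\operatorname{lk}(x,x^+)=\operatorname{lk}(\pi^{-1}L,x)\pm\pi^{-1}(\bar b)\cdot x^+ .$$
The great sphere $\pi^{-1}L$ bounds a hemisphere that maps with degree one onto a $\mathbb P^6$. So the first term is $\pm\deg\bar x=\pm1$. The second term is even, because the intersection points come in antipodal pairs. Hence $\operatorname{lk}(x,x^+)$ is odd.

Since $K_0$ is 9-connected, the class of $x$ is spherical. By Whitney's theorem it is represented by an embedded $S^{11}\subset K_0\times[0,1]$. Embed this collar in $S^{23}$ in the direction of the push-off.

The sphere is unknotted in $S^{23}$. In its standard normal trivialization, the unit normal of the collar is a map $S^{11}\to S^{11}$ of degree $\pm\operatorname{lk}(x,x^+)$. The normal bundle of the sphere in the collar is the pull-back of $TS^{11}$ by this map. It is nontrivial, because $TS^{11}$ has order two in $\pi_{10}(SO(11))$. Now regard $K_0\times[0,1]$ as a collar in $W_0$ and apply (Q1).

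*Proof for $\Sigma$.* Take a continuous map $\bar x:\mathbb P^1\to Z$ of degree one. Topologically, $\bar x^*TZ=\mathcal O(2)\oplus\mathcal O(l)$. The integer $l$ is even, by (1) and $60\mid d$. By the Smale–Hirsch theorem, we may take $\bar x$ to be a generic immersion whose differential is homotopic to the inclusion of $T\mathbb P^1=\mathcal O(2)$.

This immersion lifts to an $S^1$-equivariant immersion $S^3\to\Sigma$. A function on $\mathbb P^1$ that separates the double points turns the lift into an embedding in a collar $\Sigma\times[0,1]\subset Q$.

Decompose $T\mathbb C^{12}$ along the immersed cone $\mathbb C^2\setminus0$ into tangent and normal parts. This decomposition descends to $\mathbb P^1$. By the choice of $\bar x$, it is homotopic to an isomorphism of complex bundles
$$\mathcal O(1)^2\oplus\mathcal O(l)\oplus\bar x^*\nu\ \cong\ \mathcal O(1)^{12}.\tag{2}$$
After pulling back to $S^3$, trivialize the line bundles tautologically and $\nu$ by $dz$. The two sides of (2) then differ by an element of $\pi_3(U)\cong\pi_3(SO)$. This is the integer $\xi$ of (Q2).

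Write $\mathbb P^2=\mathbb P^1\cup_\pi D^4$. A trivialization over $S^3$ extends a bundle from $\mathbb P^1$ to $\mathbb P^2$, compatibly with sums and exterior powers. The second Chern numbers of the extensions of the two sides of (2) differ by $\pm\xi$.

The right side has $c_2=66$. The extension of $\bar x^*\nu$ has the form (1) for an extension of $\bar x^*G$, so its total Chern class is $1$ modulo $2$. The left side therefore has total Chern class $(1+h)^2$ modulo $2$, and its $c_2$ is odd. Hence $\xi$ is odd and $q=1$. ∎

### 3.3. Proof of Theorem 5

We use the same $D$ and $\varepsilon$ for both hypersurfaces. Besides the h-cobordism theorem and the generalized Poincaré conjecture, we use the following classical facts.

* Proper PL ball pairs and PL sphere pairs of codimension at least three are unknotted [Ze].
* A PL isotopy of a closed manifold in codimension at least three extends to an ambient PL isotopy [HZ].
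* Two PL embeddings of the standard ball pair in a closed, connected, locally flat manifold pair are ambient isotopic if they induce the same orientations on both members [RS, Chapter 4].
* Smooth triangulations of smooth manifolds and submanifolds exist, extend from the boundary, and are unique up to PL homeomorphism [Wh]. On a compact manifold they are bi-Lipschitz.

**Step 1. The singular loci.** By Lemma 4(1) and Smale's theorem, $Q$ is a handlebody. By Lemmas 6 and 7, it is framed isotopic to $B_b\natural U$ with $b=\chi(Z)-3$.

The homotopy 5-sphere $\partial U$ is diffeomorphic to $S^5$ [KM]. Its stable framing is standard, because $\pi_5(SO)=0$. So $\Sigma\cong\partial B_b$ as stably framed manifolds, and likewise for $\Sigma'$. We obtain a diffeomorphism $\alpha:\Sigma\to\Sigma'$ that preserves, up to homotopy, the stable framings defined by $(dz,dt)$.

Put $I=[-\varepsilon,\varepsilon]$. Lemma 4(2) and $\alpha$ give two smooth embeddings
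$$T,T':\Sigma\times D\times I\to S$$
onto neighbourhoods of $\Sigma$ and $\Sigma'$. In these coordinates, both $K$ and $K'$ are $\Sigma\times C\times0$.

**Step 2. A PL model.** Let $D_1\subset D$ be the ball of half the radius. Triangulate $D$ smoothly, with $D_1$ and $C\setminus\operatorname{int}D_1$ as subcomplexes. Identify the PL ball $D_1$ with the cone on its boundary. Replace $C\cap D_1$ by the cone on the PL sphere $C\cap\partial D_1$. This gives a proper PL 16-ball $C^\flat\subset D$ that agrees with $C$ outside $D_1$.

Replace $C$ by $C^\flat$ in every fibre of $\tau$. This gives a pair $(W^\flat,K^\flat)$ homeomorphic to $(W,K)$. Use the same $C^\flat$ for the second hypersurface.

Choose a basis of $\pi_{11}(W_0)=H_{11}(W)$, and represent it by generically immersed 11-discs attached to a small 22-disc. Remove the double points by pushing them off the boundaries of the 11-discs. Thickening gives a handlebody $H\subset\operatorname{int}W_0$ whose inclusion in $W^\flat$ is a homotopy equivalence.

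Choose also a small cubical chart $\iota:B^{21}\times B^3\to S$, centred on $K$ and disjoint from $H$ and the tube. Take it orientation preserving, with last three coordinates $(\tilde f,t)$. Choose $\iota'$ in the same way, with the same domain.

Extend the product triangulation of the tube to a smooth triangulation of $S$ in which $K^\flat$, $W^\flat$ and $H$ are subcomplexes and $\iota$ is PL. This is possible because outside the tube these sets are smooth submanifolds, with boundary where appropriate.

**Step 3. The PL knot types agree.** The manifolds $W^\flat\setminus\operatorname{int}H$, $\partial H$ and $K^\flat$ are simply connected, and $H_*(W^\flat,H)=0$. So $W^\flat\setminus\operatorname{int}H$ is an h-cobordism, hence a PL product. The product is an isotopy from $K^\flat$ to $\partial H$ in codimension three, so it extends to $S$.

By Lemmas 4(3), 6 and 7, $H$ is isotopic to $B_b\natural U$, now with $j=11$ and $b=\chi(V)-11$. The PL sphere $\partial U\subset S$ has codimension three, so it is unknotted. Hence $(S,K^\flat)$ is PL homeomorphic to $(S,\partial B_b)$.

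The same holds for $K'^\flat$. We obtain a PL homeomorphism
$$\psi_0:(S,K^\flat)\to(S,K'^\flat)$$
that preserves both orientations. By the disc theorem for pairs, we may assume $\psi_0\iota=\iota'$.

**Step 4. Matching thin tubes in the smooth part.** Choose an interior point $z^*$ of $C\setminus D_1$, and a small 16-disc $\Delta\subset C\setminus D_1$ around it. Put
$$K_1=K\setminus T(\Sigma\times D_1\times0).$$
This is a smooth 9-connected 21-manifold, framed by $(d\tilde f,dt)$. A compactly supported smooth isotopy of $K_1$ extends to a smooth isotopy of $S$ that preserves this framing and $K^\flat$.

The embedding of $\Sigma\times z^*$ in $K_1$ is null-homotopic. By general position, such an isotopy moves $T(\Sigma\times\Delta\times0)$ into the chart $\iota$, after shrinking $\Delta$. Do the same on the primed side.

We obtain two embeddings of $\Sigma\times\Delta$ in $B^{21}$. By the choice of $\alpha$, they induce homotopic stable framings on $\Sigma$. Their cores are isotopic, since $21\ge2\cdot5+2$. Their normal framings are then homotopic, since rank $16$ is in the stable range over a 5-complex. So the two embeddings are isotopic.

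Compose $\psi_0$ with these isotopies. The result carries $T$ to $T'$ on $\Sigma\times\Delta\times0$. Near this set it is smooth and preserves the normal framing. By uniqueness of tubular neighbourhoods, one more smooth isotopy gives a bi-Lipschitz homeomorphism
$$\psi_1:(S,K^\flat)\to(S,K'^\flat)\qquad\text{with}\qquad\psi_1T=T'\ \text{ on }\ \Sigma\times N,$$
where $N$ is a neighbourhood of $(z^*,0)$ in $D\times I$.

**Step 5. Restoring the singularities.** The ball pair $(D\times I,C^\flat\times0)$ has codimension three, so it is unknotted. It therefore has a PL self-homeomorphism $\theta$, equal to the identity on the boundary, with $\theta(D_1\times0)\subset N$.

Define $\Theta=T(\mathrm{id}\times\theta)T^{-1}$ and $\Theta'=T'(\mathrm{id}\times\theta)T'^{-1}$, extended by the identity. These are bi-Lipschitz homeomorphisms of $S$, preserving $K^\flat$ and $K'^\flat$ respectively. Put
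$$\psi=\Theta'^{-1}\psi_1\Theta .$$
Then $\psi(K^\flat)=K'^\flat$, and $\psi T=T'$ on all of $\Sigma\times D_1\times0$.

Outside the images of $\Sigma\times D_1\times0$ we have $K=K^\flat$ and $K'=K'^\flat$. Inside them, $K$ and $K'$ are the images of the same set $\Sigma\times(C\cap D_1)\times0$. Hence $\psi(K)=K'$. ∎

## 4. The two numbers

Put $p_j=\sum_ia_i^j$ and $p=(p_1,p_3,p_5,p_7)$, so that $p_1=d$. We need two Schur $P$-functions [Mac, III.8]:
$$P_{321}=\tfrac1{45}\bigl(d^6-5d^3p_3+9dp_5-5p_3^2\bigr),$$
$$P_{431}=\tfrac1{105}\bigl(d^8-7d^5p_3+14d^3p_5+7p_3p_5-15dp_7\bigr).$$
Pragacz's formula for skew-symmetric degeneracy loci [Pr] gives
$$\deg Z=\frac{d^3}{30}P_{321},\qquad\int_Zc_2(G)=\frac{d^3}{30}P_{431}.\tag{3}$$

To check (3) directly, let $\mathcal K$ be the tautological subbundle on the Grassmann bundle of 4-planes in $A^*$. Then $Z$ is the transverse zero locus of $u,v,w$ and of the image of $\varphi$ in $\Lambda^2A/\Lambda^2\mathcal K^\perp$. Pushing forward a symmetric polynomial $g$ in the Chern roots of $G$ gives $d^3/30$ times
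$$\sum_{|J|=4}g(a_J)\prod_{i<j\in J}(a_i+a_j)\prod_{i\in J,\ j\notin J}\frac{a_i+a_j}{a_i-a_j}.$$
This polynomial is $P_{321}$ for $g=1$, and $P_{431}$ when $g$ is the second elementary symmetric function.

By (1), $c_2(TZ)=\gamma(d)h^2-2c_2(G)$ for a fixed quadratic polynomial $\gamma\in\mathbb Q[d]$. Hence
$$\chi(Z)=\mathcal A(p):=\frac{d^3}{30}\bigl(\gamma(d)P_{321}-2P_{431}\bigr)=\frac{d^3}{105}\bigl(dp_7+R(d,p_3,p_5)\bigr).\tag{4}$$
Here $R$ is a fixed rational polynomial with no constant or linear terms.

A smooth hypersurface of degree $d$ in $\mathbb P^{11}$ has Euler characteristic
$$\beta(d)=12+\frac{(1-d)^{12}-1}{d}\ \in\ d\,\mathbb Z[d].$$
Let $V_0$ be a general one. The formula of Parusiński and Pragacz [PP] says that $\beta(d)-\chi(V)$ is the Euler integral, over $V\setminus V_0$, of the reduced Euler characteristic of the local Milnor fibre.

Along $Z$, the Milnor fibre is a bouquet of eight 8-spheres. So $\chi(V)=\beta(d)-8\chi(Z\setminus V_0)$. By (1), the canonical class of $Z$ is $(121d/30-12)h$, and adjunction gives
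$$\chi(Z\cap V_0)=-d\Bigl(\frac{151d}{30}-12\Bigr)\deg Z .$$
Therefore
$$\chi(V)+8\chi(Z)=\mathcal B(p):=\beta(d)-\frac{4d^4}{15}\Bigl(\frac{151d}{30}-12\Bigr)P_{321}.\tag{5}$$

## 5. Matching the numbers in different degrees

Put $\mathbf v(a)=(a,a^3,a^5,a^7)$ and $\delta_s=\operatorname{diag}(s,s^3,s^5,s^7)$. Let $\Gamma$ be the additive semigroup generated by $\mathbf v(1),\mathbf v(2),\dots$, and let $\Lambda$ be the group it generates.

By Vandermonde's determinant, $\Lambda\supset M_0\mathbb Z^4$ for some integer $M_0\ge1$. For the same reason, the set
$$\Omega=\{\mathbf v(t_1)+\dots+\mathbf v(t_4):0<t_1<\dots<t_4\}\subset\mathbb R^4$$
is open. Fix $\omega=(1,\omega_3,\omega_5,\omega_7)\in\Omega$. The next lemma is an easy form of the Hilbert–Kamke problem, in which the number of summands is unrestricted.

**Lemma 8.** *There is a ball $B$ around $\omega$ such that $\Lambda\cap\delta_sB\subset\Gamma$ for all large $s$.*

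*Proof.* Take a closed ball $B_1\subset\Omega$ centred at $\omega$. Take $\lambda\in(0,1)$ so small that $B_1-\delta_\lambda\omega\subset\Omega$.

If $p\in\delta_sB_1$, then $p-\delta_{\lambda s}\omega=\sum_{i=1}^4\mathbf v(st_i)$ with the $t_i$ positive and bounded. Hence, for $s$ at least some constant $s_0$,
$$p-\sum_i\mathbf v(\lceil st_i\rceil)=\delta_{\lambda s}\bigl(\omega+O(1/s)\bigr)\in\delta_{\lambda s}B_1 .$$
Iterating gives $\Lambda\cap\delta_sB_1\subset\Gamma+\mathcal F$, where $\mathcal F=\Lambda\cap\bigcup_{0<s\le s_0}\delta_sB_1$ is finite.

Since $\Lambda=\Gamma-\Gamma$, there is $p_0\in\Gamma$ with $p_0+\mathcal F\subset\Gamma$. Let $B$ be a smaller concentric ball. If $p\in\Lambda\cap\delta_sB$ and $s$ is large, then $p-p_0\in\delta_sB_1$. So $p\in\Gamma+p_0+\mathcal F\subset\Gamma$. ∎

**Proposition 9.** *There are pairs of admissible sequences with $d<d'$ arbitrarily large, $\mathcal A(p)=\mathcal A(p')$ and $\mathcal B(p)=\mathcal B(p')$.*

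*Proof.* **Size conditions.** Give $p_j$ weight $j$. Both $\mathcal A$ and $\mathcal B$ have top weight $11$. Let $\mathcal A_0,\mathcal B_0$ be their top parts.

The polynomial $\mathcal B$ does not involve $p_7$ and is affine in $p_5$, while $\mathcal A$ is affine in $p_7$. The corresponding coefficients in $\mathcal B_0$ and $\mathcal A_0$ are nonzero multiples of $d^6$ and $d^4$. Solving first for $p_5$ and then for $p_7$, we find $\eta\in(0,1)$ such that, for large $s$, the inequalities
$$\Bigl|\frac ds-1\Bigr|,\quad\Bigl|\frac{p_3}{s^3}-\omega_3\Bigr|,\quad\Bigl|\frac{\mathcal B(p)}{s^{11}}-\mathcal B_0(\omega)\Bigr|,\quad\Bigl|\frac{\mathcal A(p)}{s^{11}}-\mathcal A_0(\omega)\Bigr|\ <\ \eta\tag{6}$$
imply $p\in\delta_sB$.

**Integral coordinates.** Let $D_0$ be a common denominator of the coefficients of $R$, and put $M=360M_0D_0$. For integers $m,x,y,z$, consider
$$p=(Mm,\ 3Mx,\ My,\ M_0z)\in\Lambda .$$
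Formulas (4) and (5) become
$$\mathcal A=c_0m^3\bigl(mz+r(m,x,y)\bigr),\qquad\mathcal B=\beta(Mm)-c\,m^4(\ell m-1)\,\sigma,$$
where
$$\sigma=my-5x^2+m^3\Bigl(\frac{M^4m^3}9-\frac{5M^2x}3\Bigr)\in\mathbb Z.\tag{7}$$
Here $c_0\ne0$ is a constant, $r$ has integer coefficients, and $c=16M^6/25$ and $\ell=151M/360$ are integers. As $y$ varies, $\sigma$ takes every integer value congruent to $-5x^2$ modulo $m$.

**The degrees.** Fix $n$ coprime to $c\ell$, so large that $n'=n+c\ell$ satisfies $n'/n<1+\eta$. For $m$ with $\ell m\equiv1\pmod n$, define $g$ and $m'$ by
$$\ell m-1=ng,\qquad m'=m+cg .$$
Then $\ell m'-1=n'g$ and $m<m'<(1+\eta)m$.

Increasing $m$ by $n$ increases $m'$ by $n'$, which is coprime to $n$. So there is an invertible residue class of $m$ modulo $n^2$ for which also $m'\equiv1\pmod n$. By Dirichlet's theorem, take $m$ to be a large prime in this class. Then $mn$ and $m'n'$ are coprime. Put $s=Mm$. Both $d=Mm$ and $d'=Mm'$ satisfy the first inequality in (6).

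**Matching $\mathcal B$.** We look for a solution with $\sigma'=m'\rho$, where $\rho\in\mathbb Z$. The equation $\mathcal B(p)=\mathcal B(p')$ reads
$$nm^4\sigma-n'm'^5\rho=\frac{\beta(Mm)-\beta(Mm')}{cg}.$$
The right side is an integer, because $cg=m'-m$. The two coefficients on the left are coprime. So there are solutions, and they have $\sigma=\sigma_0+n'm'^5i$ with $i\in\mathbb Z$ arbitrary.

Increasing $i$ by one changes the common value of $\mathcal B$ by $cgnn'm^4m'^5=O(m^{10})$. So the third inequality in (6) holds for at least $\eta_1m$ consecutive values of $i$, where $\eta_1>0$ is independent of $m$.

By the Pólya–Vinogradov inequality, the sum of the Legendre symbol modulo $m$ over any interval is $O(\sqrt m\log m)$. Since $m\nmid5n'm'$, one of these values of $i$ makes $-5\sigma$ a square modulo $m$. Fix such an $i$.

Choose $x$ with $-5x^2\equiv\sigma\pmod m$, and choose $x'\equiv0\pmod{m'}$. We can do this with $3Mx$ and $3Mx'$ within $O(m)$ of $\omega_3s^3$, so that the second inequality in (6) holds. Equation (7) and its primed version then determine integers $y$ and $y'$.

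**Matching $\mathcal A$.** The equation $\mathcal A(p)=\mathcal A(p')$ reads
$$m^4z-m'^4z'=m'^3r(m',x',y')-m^3r(m,x,y).$$
It is solvable because $m$ and $m'$ are coprime. Along its solutions, the common value of $\mathcal A$ moves in steps of size $O(m^8)$. So we can also satisfy the last inequality in (6).

By Lemma 8, $p$ and $p'$ are the power sums of two sequences of positive integers. By its proof, each sequence has length at least four. Append a zero to any sequence of odd length. Both sequences are then admissible. ∎

## 6. Proofs of the main results

*Proof of Theorem 1.* Take two sequences from Proposition 9, and build $f$ and $f'$ as in Section 2. By (4) and (5), $\chi(Z)=\chi(Z')$ and $\chi(V)=\chi(V')$. Let $\psi$ be given by Theorem 5. Put $\Psi(rx)=r\psi(x)$ for $x\in S$ and $r\ge0$. For $x,y\in S$ we have
$$\|rx-sy\|^2=(r-s)^2+rs\|x-y\|^2,$$
so $\Psi$ is bi-Lipschitz. It maps the cone $X\times0$ over $K$ onto the cone $X'\times0$ over $K'$. ∎

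*Proof of Corollary 2.* The multiplicity of a cone at its vertex is its degree. For (1), take $X\times\mathbb C^{n-12}$ and $X'\times\mathbb C^{n-12}$. For (2), take $X\times0$ and $X'\times0$ in $\mathbb C^{12}\times\mathbb C^{c-1}$, with the map $\Psi\times\mathrm{id}_{\mathbb R^{2c-3}}$.

For (3), the Milnor fibre $f^{-1}(1)$ is a $d$-fold cover of $\mathbb P^{11}\setminus V$. Its Euler characteristic is $d(12-\chi(V))$. The numbers $\gamma(d)$, $P_{321}$ and $P_{431}$ are integers, so (4) and (5) show that $d$ divides $\chi(V)$. In particular $\chi(V)\ne12$. Since $\chi(V)=\chi(V')$ and $d\ne d'$, the two Milnor fibres have different Euler characteristics. ∎

The homotopy type of the Milnor fibre of an irreducible hypersurface germ is an embedded topological invariant [Lê]. So no homeomorphism of $(\mathbb C^{12},0)$ maps $X$ to $X'$, and the factor $\mathbb R$ in Theorem 1 cannot be removed for these examples.
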